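\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Lemma}[thm]{Lemma}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\title{On the multiplicity and position of the $a$-points of the Riemann zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An $a$-point of the Riemann zeta function is a solution of $\zeta(s)=a$. We prove two unconditional results that hold for every $a\neq0$. First, more than $83.62\%$ of the $a$-points are simple. Gonek, Lester and Milinovich had obtained a positive proportion under unproved hypotheses. Second, a positive proportion of the $a$-points lie strictly to the right of the critical line, and a proportion greater than $\frac12$ lie strictly to its left. This is a weak form of Selberg's conjecture that the two proportions are $\frac14$ and $\frac34$.
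\end{abstract}

\maketitle

\section{Introduction}
Fix a complex number $a\neq0$. A \emph{nontrivial $a$-point} is a solution $\rho_a=\beta_a+i\gamma_a$ of $\zeta(s)=a$ with $\beta_a>0$. These points lie in a vertical strip. Landau \cite{BLL} showed that the number with $1<\gamma_a\le T$, counted with multiplicity, is
\begin{equation}\label{landau}
N_a(T)=\frac{T}{2\pi}\log\frac{T}{2\pi e c_a}+O_a(\log T),
\end{equation}
where $c_1=2$ and $c_a=1$ otherwise. Levinson \cite{Lev} proved that almost all of them are close to the critical line. In this paper we ask how many are simple, and on which side of the line they fall. All $a$-points are simple unless $a$ is one of the countably many critical values of $\zeta$, so the difficulty in the first question is to treat \emph{every} $a$.

\subsection{Motivation and Previous Results}
Assuming the Riemann hypothesis (RH), Selberg showed that half of the $a$-points lie to the left of the critical line, at distances of order $\sqrt{\log\log T}/\log T$; see \cite{Sel,Tsang}. He conjectured that the other half splits evenly, leaving $\frac34$ on the left and $\frac14$ on the right. Lester \cite{Lester} proved unconditionally that at most half lie on the line. To our knowledge, it was not known even on RH that a positive proportion lie on the right, or that the proportion on the left exceeds $\frac12$.

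Garunk\v{s}tis and Steuding \cite{GS} proved that infinitely many $a$-points are simple. Gonek, Lester and Milinovich \cite{GLM} obtained a positive proportion under unproved hypotheses, and an unconditional result in fixed strips to the right of the line. Such strips contain only $O(T)$ of the points counted in \eqref{landau}. Hu and Wu \cite{HW} approached the question through Nevanlinna theory, a method that leaves room for exceptional values of $a$. On RH, $\zeta'$ does not vanish in $0<\Re s<\frac12$ \cite{Speiser}. So Selberg's theorem gives the proportion $\frac12$ of simple $a$-points on RH, and his conjecture would raise this to $\frac34$.

For $a=0$, an argument found by Claude and verified by Alp\"oge and Furman \cite{AF} shows that at least $67.25\%$ of the zeros are simple and on the line. This is the constant of Montgomery and Taylor \cite{MT}. Lamzouri \cite{Lam1} gave a shorter proof, and the constant has since been improved, for instance in \cite{Kn}. Lamzouri \cite{Lam2} has also studied isolated zeros and applied them to sums of two Dirichlet $L$-functions, using the method of Bombieri and Hejhal \cite{BH}.

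\subsection{Main Results}
Both theorems are unconditional.

\textbf{Setting and notations:} Among the points counted by $N_a(T)$, let $N_a^s(T)$ be the number of simple ones. Let $N_a^+(T)$, $N_a^0(T)$ and $N_a^-(T)$ be the numbers with $\beta_a>\frac12$, $\beta_a=\frac12$ and $\beta_a<\frac12$. Nontrivial zeros of $\zeta$ are written $\rho=\beta+i\gamma$, and $p$ denotes a prime. The size of a multiset $S$ is $|S|$. Hardy's function $Z(t)=e^{i\theta(t)}\zeta(\frac12+it)$ is real for real $t$, and $\theta'(t)=\frac12\log\frac t{2\pi}+O(1/t)$.

\begin{thm}\label{simple}
For every $a\neq0$,
\[
\liminf_{T\to\infty}\frac{N_a^s(T)}{N_a(T)}\ \ge\ \frac54-\frac1{2\sqrt2}\cot\frac1{\sqrt2}=0.83625\ldots.
\]
\end{thm}

\begin{thm}\label{sides}
There is an absolute constant $c>0$ such that for every $a\neq0$,
\[
\liminf_{T\to\infty}\frac{N_a^+(T)}{N_a(T)}\ge c,\qquad
\liminf_{T\to\infty}\frac{N_a^-(T)}{N_a(T)}\ge\frac12+c .
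\]
In particular, $\limsup_{T\to\infty}N_a^0(T)/N_a(T)\le\frac12-2c$.
\end{thm}

\subsection{Remarks}
We do not prove Selberg's conjecture, nor that almost all $a$-points are simple. The constant $c$ is effective but small, and we have not computed it. Table \ref{table} compares our bounds with the earlier ones.

\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
Proportion of $a$-points & Earlier & This paper & Expected\\
\hline
simple & $\ge1/2$ on RH & $\ge0.8362$ & $1$\\
left of the line & $\ge1/2$ on RH & $\ge1/2+c$ & $3/4$\\
right of the line & no positive bound & $\ge c$ & $1/4$\\
on the line & $\le1/2$ & $\le1/2-2c$ & $0$\\
\hline
\end{tabular}
\caption{Bounds valid for every $a\neq0$.}\label{table}
\end{table}

Lemma \ref{gram} below shows that Selberg's conjecture is a statement about the values of $\zeta$ at shifted Gram points. As Lester \cite{Lester} points out, one obstacle to controlling these values is that a positive proportion of those points might be extremely close to zeros. Our arguments allow for this possibility and do not exclude it.

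\subsection{Heuristics and ideas of proof}
We follow the idea used by Ghosh \cite{Ghosh} to count the components of the lemniscate $\{|P_n|<1\}$ of a polynomial with random roots on the unit circle. There $\log|P_n|$ obeys a central limit theorem on a scale that overwhelms all local factors. Near half of the roots the modulus is huge, and the root forms a tiny isolated component. Near the other half the modulus is tiny, and a whole neighbourhood lies in the lemniscate. For $L$-functions, this kind of domination goes back to Selberg \cite{Sel} and to Bombieri and Hejhal \cite{BH}.

We apply the idea to the lemniscate $\{|\zeta|<|a|\}$, whose boundary contains the $a$-points. In a window of boundedly many zero spacings, the size of $\zeta$ is governed by a single Gaussian variable $G$. If $G>0$, each zero that is separated from the others forms an isolated component, which carries one simple $a$-point. If $G<0$, the window lies inside the lemniscate. The boundary then runs well to the left of the line, where $\zeta$ is close to an exponential and its $a$-points are simple.

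We also need to know that the sign of $G$ does not affect the second-order statistics of the zeros. This lets us apply the inequality of \cite{AF,Lam1} on the event $G>0$ alone, and gives the proportion $\frac12+\frac12\cdot0.6725$.

For Theorem \ref{sides}, the argument principle identifies $N_a^+$ with the number of shifted Gram points at which $\zeta/a>1$. This takes the place of the count of components by critical values in \cite{Ghosh}. If a window with $G>0$ contains no such point, it contains almost its full share of zeros. But a positive proportion of these windows contain fewer. Fluctuations of this kind were used by Selberg and Fujii to show that Gram's law fails; see \cite{Fujii} for the underlying moment estimates.

\section{Preliminary Lemmas}
Let $\tau$ be uniformly distributed on $[T,2T]$. Put $L=\log T$, $V=\sqrt{\frac12\log L}$, $X=T^{1/\log L}$, and
\[
s(z)=\frac12+i\tau+\frac{2\pi iz}{L},\qquad f(z)=\zeta(s(z)),\qquad G=\frac1V\Re\sum_{p\le X}p^{-1/2-i\tau}.
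\]
We always write $z=x+iy$. The real axis corresponds to the critical line, and $y>0$ to its left side. Let $\Xi$ be the multiset of those $z$ for which $s(z)$ is a nontrivial zero. It is invariant under conjugation. For a positive integer $M$ and a number $H\ge1$, define
\[
\Xi_M=\{z\in\Xi:0\le x\le M\},\qquad W(u)=\sum_{z\in\Xi}\frac{e^{2\pi|y|}}{(1+|x-u|)^{16}},\qquad \mathcal W=\{W(0)\le H,\ W(M)\le H\}.
\]
The definition of $W(0)$ shows that
\begin{equation}\label{bounded}
\text{on $\mathcal W$, there are $O_{R,H}(1)$ points of $\Xi$ with $|x|\le R$, and each has $|y|=O_{R,H}(1)$.}
\end{equation}
Let $\Psi(b)$ be the probability that a standard normal variable exceeds $b$. All parameters are fixed before $T\to\infty$. A statement holds \emph{with high probability} on an event if it holds on that event apart from a set of probability $o(1)$.

We use two classical estimates.

\begin{thm}[\textbf{Selberg}; {\cite[Theorem 9.19(C)]{Tit}}]\label{density}
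Uniformly for $\frac12\le\sigma\le1$, the number of zeros with $\beta>\sigma$ and $0<\gamma\le T$ is $O(T^{1-(\sigma-1/2)/4}\log T)$.
\end{thm}

\begin{thm}[\textbf{Montgomery--Vaughan}; \cite{MV}]\label{mv}
For all complex $b_n$, we have $\E\big|\sum_{n\le T}b_nn^{-i\tau}\big|^2\ll\sum_{n\le T}|b_n|^2$.
\end{thm}

\begin{Lemma}[\textbf{Zeros near the window}]\label{tight}
For each $\epsilon>0$ there is an $H$, independent of $M$, such that $\Prob(\mathcal W)\ge1-\epsilon$ for all large $T$.
\end{Lemma}
\begin{proof}
Fix $u$. Since $t\mapsto t^{1/8}$ is subadditive,
\[
W(u)^{1/8}\le\sum_\rho T^{|\beta-1/2|/8}\Big(1+\Big|\frac{(\gamma-\tau)L}{2\pi}-u\Big|\Big)^{-2}.
\]
Zeros with $|\gamma|>3T$ contribute $o(1)$. For each of the others, the last factor has expectation $O(1/(TL))$. By Theorem \ref{density} and the symmetry of the zeros,
\[
\sum_{|\gamma|\le3T}T^{|\beta-1/2|/8}\ll TL+L\int_0^{1/2}T^{r/8}\,T^{1-r/4}L\,dr\ll TL.
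\]
Thus $\E W(u)^{1/8}$ is at most an absolute constant for large $T$. Markov's inequality completes the proof.
\end{proof}

The next lemma is a version of the hybrid formulas in \cite{BH,GHK}.

\begin{Lemma}[\textbf{Primes and nearby zeros}]\label{hybrid}
There are weights $v_n\in[0,1]$, equal to $1$ for $n\le T^{1/4}$ and to $0$ for $n\ge T^{1/2}$, with the following properties. Put
\[
Q(z)=\sum_{n\ge2}\frac{\Lambda(n)v_n}{n^{s(z)}},\qquad P(z)=\sum_{n\ge2}\frac{\Lambda(n)v_n}{n^{s(z)}\log n}.
\]
Fix $R$. For $|x|\le R$, $y\le1$ and $z\notin\Xi$,
\begin{align}
\frac{\zeta'}{\zeta}(s(z))&=-Q(z)+O_R\Big(1+\frac{L\,W(0)}{\dist(z,\Xi)}\Big),\label{logder}\\
\log|f(z)|&=\Re P(z)-\sum_{z'\in\Xi}\log^+\frac1{\pi|z-z'|}+O_R(1+W(0)).\label{logmod}
\end{align}
For $|x|\le R$ and $-RV\le y\le2$,
\begin{equation}\label{primes}
\E\Big|P(z)-\sum_{p\le X}p^{-1/2-i\tau}\Big|^2\ll_R\log\log L=o(V^2).
\end{equation}
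\end{Lemma}
\begin{proof}
Fix a smooth function $\omega\ge0$ supported in $(\frac12,1)$ with integral $1$. Put $\ell=L/2$, $v_n=\int_{(\log n)/\ell}^\infty\omega$ and $\tilde\omega(w)=\int\omega(r)e^{-wr}\,dr$. For $w=w_1+iw_2$, integration by parts gives
\begin{equation}\label{omega}
|\tilde\omega(w)|\ll\max(e^{-w_1},e^{-w_1/2})(1+|w_2|)^{-16}.
\end{equation}
Evaluate $\frac1{2\pi i}\int_{(2)}\frac{\zeta'}{\zeta}(s+w)\tilde\omega(-w\ell)\frac{dw}w$ once by the Dirichlet series and once by moving the contour to the left. For $\Re s\ge0$ and $T/2\le\Im s\le3T$ this gives
\begin{equation}\label{explicit1}
\frac{\zeta'}{\zeta}(s)=-\sum_n\frac{\Lambda(n)v_n}{n^s}+\sum_\rho\frac{\tilde\omega((s-\rho)\ell)}{s-\rho}+O(e^{-\Re s}/T).
\end{equation}
The error term accounts for the pole and the trivial zeros.

Take $s=s(z)$ and $\rho=s(z')$. Then $w=(s-\rho)\ell=\pi i(z-z')$, and $y\le1$ implies $-w_1\le\pi+\pi|y'|$. Hence the quantity
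\[
m(w)=\max(1,e^{-w_1})(1+|w_2|)^{-16}
\]
has sum $O_R(W(0))$ over $z'\in\Xi$. Together with \eqref{omega}, this proves \eqref{logder}.

For $w_2\ne0$ we have
\[
\Re\int_0^\infty\frac{\tilde\omega(w+r)}{w+r}\,dr=\log^+\frac1{|w|}+O(m(w)).
\]
Indeed, where $|w_1+r|\le2$ and $|w_2|\le1$, the integrand is $(w+r)^{-1}+O(1)$, and $\Re(w+r)^{-1}$ is the derivative of $\log|w+r|$. Elsewhere $|w+r|\ge1$, and \eqref{omega} applies. Integrating \eqref{explicit1} horizontally from $s$ to $+\infty$ now gives \eqref{logmod} when $\Im s$ is not an ordinate of a zero. The remaining cases follow by continuity.

For \eqref{primes} we use Theorem \ref{mv}. A prime $p\le X$ has coefficient $p^{-1/2}(p^{-2\pi iz/L}-1)\ll_R p^{-1/2}/V$, so these primes contribute $O_R(1)$. The larger primes contribute $\ll\sum_{X<p\le T}1/p\ll\log\log L$. The higher prime powers contribute $O(1)$.
\end{proof}

\begin{Lemma}[\textbf{Inside or outside the lemniscate}]\label{dichotomy}
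Fix $M,H$ and $\epsilon,\delta>0$, and let $\mathcal R_M=\{-1\le x\le M+1,\ |y|\le1\}$. The following hold with high probability on $\mathcal W$.
\begin{enumerate}
\item[(i)] If $G<-\epsilon$, then $|f|\le e^{-\epsilon V/2}$ on $\mathcal R_M$.
\item[(ii)] If $G>\epsilon$, then $|f(z)|\ge e^{\epsilon V/2}$ for every $z\in\mathcal R_M$ with $\dist(z,\Xi)\ge\delta$.
\end{enumerate}
\end{Lemma}
\begin{proof}
By \eqref{primes} and the sub-mean value inequality on discs of radius $1$, we have $\E\sup_{\mathcal R_M}|\Re P-VG|^2=o(V^2)$. The sum in \eqref{logmod} is nonnegative. By \eqref{bounded}, it is $O_{M,H,\delta}(1)$ when $\dist(z,\Xi)\ge\delta$. Both claims follow from \eqref{logmod}.
\end{proof}

\begin{Lemma}[\textbf{Independence from $G$}]\label{indep}
The variable $G$ converges in law to a standard normal variable. Let $\phi$ be smooth and supported in $[-\lambda,\lambda]$, where $\lambda<1$, and suppose that $h(z)=\int\phi(\alpha)e^{2\pi i\alpha z}\,d\alpha$ is real on $\R$. Put $\sigma_h^2=\int|\alpha||\phi(\alpha)|^2\,d\alpha$. Then there is a real random variable $Y$ such that
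\begin{equation}\label{linear}
\E\Big|\sum_{z\in\Xi}h(z)-\phi(0)-Y\Big|^2\to0
\end{equation}
and, for all real $b$ and $t$,
\begin{equation}\label{twisted}
\E\big[\one_{\{G>b\}}(t+Y)^2\big]\to\Psi(b)(t^2+\sigma_h^2).
\end{equation}
If $\lambda\le\frac12$, then also $\limsup\E Y^4\ll\sigma_h^4$, with an absolute constant.
\end{Lemma}
\begin{proof}
The Guinand--Weil explicit formula \cite[\S5.5]{IK} and Stirling's formula give
\begin{equation}\label{weil}
\sum_{z\in\Xi}h(z)=\phi(0)-\frac2L\Re\sum_n\frac{\Lambda(n)}{n^{1/2+i\tau}}\,\phi\Big(\frac{\log n}L\Big)+O_\phi\Big(\frac1L\Big).
\end{equation}
Let $Y=D+\overline D$, where
\[
D=\sum_{X<p\le T^\lambda}d_p\,p^{-i\tau},\qquad d_p=-\frac{\log p}{L\sqrt p}\,\phi\Big(\frac{\log p}L\Big).
\]
By Theorem \ref{mv}, the terms of \eqref{weil} omitted from $Y$ have mean square $O((\log X/L)^2)=o(1)$. This proves \eqref{linear}. Mertens' theorem gives $2\sum|d_p|^2\to\sigma_h^2$. The fourth moment bound follows by applying Theorem \ref{mv} to $D^2$.

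Now fix $j\ge0$. We can expand $G^j=\sum c_{m,n}(m/n)^{-i\tau}$, with $m,n\le X^j$ and $\sum|c_{m,n}|\le X^j=T^{o(1)}$. We compare $\E[G^j(t+Y)^2]$ with the same expectation in the model where the $p^{-i\tau}$ are independent and uniform on the unit circle. The diagonal terms agree. An off-diagonal term $(r/r')^{-i\tau}$ has expectation $O(1/(T|\log(r/r')|))$.

In the terms coming from $1$, $D$, $D^2$ and their conjugates, one of $r,r'$ is at most $X^j$. Then $|\log(r/r')|\gg X^{-j}$, and the total error is $\ll T^{-1}X^{2j}(1+\sum|d_p|)^2\ll T^{\lambda-1+o(1)}$. For the terms coming from $|D|^2$, we use $d_p\ll p^{-1/2}$ and the elementary bound
\[
\sum_{r\ne r'\le N}\frac1{\sqrt{rr'}\,|\log(r/r')|}\ll N\log N
\]
with $N=X^jT^\lambda$. The total error is again $O(T^{\lambda-1+o(1)})$.

In the model, $G$ and $Y$ are independent, $\E Y=0$ and $\E Y^2\to\sigma_h^2$. Moreover $G$ is a sum of independent centred variables bounded by $1/V$, with total variance tending to $1$, so its moments tend to the Gaussian ones. Hence the moments of the positive measure $S\mapsto\E[\one_{\{G\in S\}}(t+Y)^2]$ tend to those of $t^2+\sigma_h^2$ times the normal law. The method of moments gives \eqref{twisted}. The case $\phi=0$, $t=1$ gives the first assertion.
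\end{proof}

Let $\eta\in C_c^\infty(-\frac12,\frac12)$ be real and even, with $\int\eta^2=1$. Put
\[
k_z(u)=\int\eta(\alpha)e^{2\pi i\alpha(z-u)}\,d\alpha\qquad(u\in\R).
\]
Then $k_{\bar z}=\overline{k_z}$. Also $\int_\R k_z(u)^2\,du=1$ for every complex $z$, by Plancherel's theorem and analytic continuation. For a conjugation-invariant multiset $S$, define the real kernel
\[
B_S(u,v)=\sum_{z\in S}k_z(u)k_z(v).
\]
We write $\|\cdot\|$ for the norm of $L^2(\R^2)$, and $I=[0,M]$.

\begin{Lemma}[\textbf{Restriction to a window}]\label{window}
Let $h_M(z)=\int_Ik_z(u)^2\,du$. On $\mathcal W$, with constants depending only on $\eta$,
\[
|\Xi_M|=\sum_{z\in\Xi}h_M(z)+O(H),\qquad \|B_{\Xi_M}-\one_{I\times I}B_\Xi\|\ll H.
\]
Lemma \ref{indep} applies to $h_M$, with $\phi(0)=M$ and $\sigma_{h_M}^2\asymp\log M$ for large $M$.
\end{Lemma}
\begin{proof}
We have $|k_z(u)|\ll e^{\pi|y|}(1+|x-u|)^{-17}$. Let $d(x)=\min(|x|,|x-M|)$, and let $J$ be whichever of $I$ and $\R\setminus I$ does not contain $x$. Then
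\[
\|k_z\|_{L^2(\R)}\ll e^{\pi|y|},\qquad\|k_z\|_{L^2(J)}\ll e^{\pi|y|}(1+d(x))^{-16}.
\]
So each $z\in\Xi$ contributes $O(e^{2\pi|y|}(1+d(x))^{-16})$ to either error. The sum of these contributions is $O(W(0)+W(M))$. Finally, $h_M$ corresponds to
\[
\phi(\alpha)=(\eta*\eta)(\alpha)\,\frac{1-e^{-2\pi iM\alpha}}{2\pi i\alpha},
\]
and $(\eta*\eta)(0)=1$. This gives the last assertion.
\end{proof}

For a set $\mathcal A\subset\mathbb C$, define its lower density by
\[
\underline d(\mathcal A)=\liminf_{T\to\infty}\frac{|\{s\in\mathcal A:1<\Im s\le T\}|}{\frac T{2\pi}\log T}.
\]

\begin{Lemma}[\textbf{From windows to densities}]\label{average}
Suppose that $\mathcal A$ has $O(\log t)$ points with $t\le\Im s\le t+1$, for $t\ge2$. If
\[
\liminf_{T\to\infty}\E\big|\{z:s(z)\in\mathcal A,\ -1\le x\le M+1\}\big|\ge m,
\]
then $\underline d(\mathcal A)\ge m/(M+2)$.
\end{Lemma}
\begin{proof}
A point of $\mathcal A$ is counted with probability at most $2\pi(M+2)/(TL)$, and only if its height lies in $[T-1,2T+1]$. So at least $(m/(M+2)-o(1))TL/(2\pi)$ points have height in $(T,2T]$. Now sum over dyadic ranges.
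\end{proof}

The last lemma is deterministic. Write $a=|a|e^{i\varphi}$, and fix $t_0$ such that $\theta'(t)>0$ for $t\ge t_0$. Following \cite{Lester}, call $t>t_0$ a \emph{shifted Gram point} if $\theta(t)+\varphi\in\pi\mathbb Z$. At such a point $\zeta(\frac12+it)/a$ is real. Let $\mathcal G_a^+$, $\mathcal G_a^0$ and $\mathcal G_a^-$ be the sets of points $\frac12+it$, with $t$ a shifted Gram point, at which this number is $>1$, $=1$ and $<1$ respectively.

\begin{Lemma}[\textbf{Sides and Gram points}]\label{gram}
For each $*\in\{+,0,-\}$,
\[
N_a^*(T)=|\{s\in\mathcal G_a^*:\Im s\le T\}|+O_a(T).
\]
\end{Lemma}
\begin{proof}
If $t\ge t_0$ and $\zeta(\frac12+it)\ne0$, then
\begin{equation}\label{turn}
\Re\frac{\zeta'}{\zeta}\Big(\frac12+it\Big)=\frac d{dt}\arg\zeta\Big(\frac12+it\Big)=-\theta'(t)<0.
\end{equation}
So the $a$-points on the line above height $t_0$ are simple. Since $Z$ is real, they are exactly the points of $\mathcal G_a^0$, as observed in \cite{Lester}.

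For the case $*=+$, we may assume that $t_0$ and $T$ are not ordinates of $a$-points. Consider the rectangle $\frac12\le\Re s\le A$, $t_0\le\Im s\le T$, where $A=A(a)$ is large. Along its top, bottom and right sides, $\arg(\zeta-a)$ varies by $O_a(T)$. This is the standard estimate in the proof of \eqref{landau}: the horizontal sides give $O(\log T)$ by Jensen's formula \cite[\S9.4]{Tit}, and on the right side $\zeta-a$ is dominated by $1-a$, or by $2^{-s}$ if $a=1$.

Keeping $T$ fixed, replace $a$ by $a'=(1+\epsilon)a$ with $\epsilon>0$ sufficiently small. An $a$-point on the line moves by $\epsilon\zeta/\zeta'+O(\epsilon^2)$, and so it moves to the left by \eqref{turn}. Hence $\zeta-a'$ has no zeros on the boundary of the rectangle, and it has $N_a^+(T)+O_a(1)$ zeros inside. The variation of the argument along the three sides above changes by at most $1$.

For $t_0<t\le T$, the curve $\zeta(\frac12+it)/a$ meets the ray $(1+\epsilon,\infty)$ exactly at the points of $\mathcal G_a^+$. By \eqref{turn}, each crossing is transversal and clockwise. So as we descend the left side, $\arg(\zeta-a')$ increases by $2\pi$ times the number of crossings, up to $O(1)$. The argument principle gives the case $*=+$.

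Finally, there are $\theta(T)/\pi+O(1)=N_a(T)+O_a(T)$ shifted Gram points up to $T$. The case $*=-$ follows by subtraction.
\end{proof}

\section{Proof of Theorem \ref{simple}}
Fix $\epsilon\in(0,\frac12)$, and take $H=H(\epsilon)$ from Lemma \ref{tight}. We find simple $a$-points separately on the events $G>\epsilon$ and $-1/\epsilon<G<-\epsilon$.

\textbf{(Points near the line)} Call $z\in\Xi$ \emph{$\delta$-isolated} if it is real and simple, and its distance from the rest of $\Xi$ exceeds $2\delta$. To count such zeros we use the following inequality. It is \cite[Proposition 2.1]{Lam1}, a form of the rank--trace inequality of \cite{AF}. We include the short proof.

\begin{Lemma}\label{rank}
A finite conjugation-invariant multiset $S$ has at least $2|S|-\|B_S\|^2$ simple real elements.
\end{Lemma}
\begin{proof}
Let $n$ be the number of simple real elements. View $B=B_S$ as a symmetric operator of finite rank on the real space $L^2(\R)$. Write $B=B_1+B_2$, where $B_1\ge0$ comes from the simple real elements. Then $\tr B=|S|$ and $\tr B_2=|S|-n$. A conjugate pair contributes $2(\Re k_z\otimes\Re k_z-\Im k_z\otimes\Im k_z)$ to $B_2$.

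Let $U_2$ be the span of the functions $\Re k_z$, where $z\in S$ is multiple or non-real. Then $\dim U_2\le(|S|-n)/2$. Choose $U_1\perp U_2$, with $\dim U_1\le n$, such that $U_1\oplus U_2$ contains $k_z$ for every simple real $z\in S$. Let $\Pi_1,\Pi_2$ be the orthogonal projections onto $U_1,U_2$.

The form $B_2$ is nonpositive on $U_2^\perp$, and $B$ is nonpositive on $(U_1\oplus U_2)^\perp$. Therefore
\[
\tr(B\Pi_2)\ge\tr(B_2\Pi_2)\ge|S|-n,\qquad\tr(B(\Pi_1+\Pi_2))\ge|S|.
\]
Expanding $\|B-\Pi_1-2\Pi_2\|^2\ge0$, we obtain
\[
\|B\|^2\ge2|S|+2(|S|-n)-\dim U_1-4\dim U_2\ge2|S|-n.\qedhere
\]
\end{proof}

Define
\[
C(\eta)=\int\eta(\alpha)^4\,d\alpha+\iint|\alpha-\alpha'|\,\eta(\alpha)^2\eta(\alpha')^2\,d\alpha\,d\alpha'.
\]

\begin{Lemma}[\textbf{Isolated zeros where $\zeta$ is large}]\label{isolated}
Let $\mathcal E=\mathcal W\cap\{G>\epsilon\}$. There is a $\delta=\delta(M,H,\eta)\in(0,1)$ such that the number $n_\delta$ of $\delta$-isolated zeros in $I$ satisfies
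\[
\liminf_{T\to\infty}\E[\one_{\mathcal E}\,n_\delta]\ge M\big(\Psi(\epsilon)(2-C(\eta))-2\epsilon\big)-O_{\eta,H}(\sqrt M).
\]
\end{Lemma}
\begin{proof}
Work on $\mathcal W$. Join two elements of $\Xi_M$ if their distance is at most $2\delta$, and consider the resulting clusters. A cluster that contains a real point is invariant under conjugation. Move all its elements to one of its real points, and leave the other clusters unchanged. This gives a conjugation-invariant multiset $S$ with $|S|=|\Xi_M|$.

By \eqref{bounded}, each element moves by $O_{M,H}(\delta)$ inside a bounded set. The map $z\mapsto k_z\in L^2(\R)$ is Lipschitz on bounded sets. So we can fix $\delta$, depending only on $M,H,\eta$, such that $\|B_S\|^2\le\|B_{\Xi_M}\|^2+1$. Every simple real element of $S$ is $\delta$-isolated in $\Xi$, with at most one exception at each end of $I$. Lemma \ref{rank} therefore gives
\begin{equation}\label{pointwise}
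n_\delta\ge2|\Xi_M|-\|B_{\Xi_M}\|^2-3\qquad\text{on }\mathcal W.
\end{equation}

By Lemmas \ref{tight}, \ref{indep} and \ref{window},
\begin{equation}\label{first}
\liminf_{T\to\infty}\E[\one_{\mathcal E}|\Xi_M|]\ge M(\Psi(\epsilon)-\epsilon)-O_\eta\big(H+\sqrt{\log(M+1)}\big).
\end{equation}

For the quadratic term, note that $B_\Xi(u,v)=\sum_{z\in\Xi}h(z)$ with $h(z)=k_z(u)k_z(v)$. This $h$ corresponds to
\[
\phi_{u,v}(\alpha)=e^{-2\pi i\alpha v}\int\eta(r)\eta(\alpha-r)e^{-2\pi ir(u-v)}\,dr.
\]
Lemma \ref{indep} gives
\[
\E\big[\one_{\{G>\epsilon\}}B_\Xi(u,v)^2\big]\to\Psi(\epsilon)\Big(\phi_{u,v}(0)^2+\int|\alpha||\phi_{u,v}(\alpha)|^2\,d\alpha\Big).
\]
By \eqref{weil} and Theorem \ref{mv}, the left side is bounded uniformly for $u,v\in I$. We may therefore integrate over $I\times I$. Plancherel's theorem gives
\[
\int_\R|\phi_{u,v}(\alpha)|^2\,du=\int\eta(r)^2\eta(\alpha-r)^2\,dr.
\]
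Since $\eta$ is even, it follows that
\[
\limsup_{T\to\infty}\E\big[\one_{\{G>\epsilon\}}\|\one_{I\times I}B_\Xi\|^2\big]\le\Psi(\epsilon)C(\eta)M.
\]
Lemma \ref{window} and Minkowski's inequality now yield
\begin{equation}\label{second}
\limsup_{T\to\infty}\E\big[\one_{\mathcal E}\|B_{\Xi_M}\|^2\big]\le\Psi(\epsilon)C(\eta)M+O_{\eta,H}(\sqrt M).
\end{equation}
Inserting \eqref{first} and \eqref{second} in \eqref{pointwise} proves the lemma.
\end{proof}

By Lemma \ref{dichotomy}(ii), with high probability on $\mathcal E$ we have $|f|>|a|$ on the circle of radius $\delta$ around each $\delta$-isolated zero in $I$. Each such zero thus forms an isolated component of the lemniscate. By Rouch\'e's theorem, $f-a$ has exactly one zero in each of these disjoint discs, counted with multiplicity. So the window $-1\le x\le M+1$ contains at least $n_\delta$ simple $a$-points. Since $n_\delta$ is bounded on $\mathcal W$, the exceptional event changes the expectation in Lemma \ref{isolated} by $o(1)$.

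\textbf{(Points to the left of the line)} Here we locate the points that Selberg found on RH, and show that they are simple.

\begin{Lemma}\label{left}
With high probability on $\mathcal W\cap\{-1/\epsilon<G<-\epsilon\}$, the function $f-a$ has at least $M$ simple zeros with $-1\le x\le M+1$ and $0<y\ll_\epsilon V$.
\end{Lemma}
\begin{proof}
Put $y_1=\epsilon V/(4\pi)$ and $y_2=V/(\pi\epsilon)$. Let
\[
\mathcal R=\{-2\le x\le M+2,\ y_1/2\le y\le2y_2\},
\]
and let $\mathcal R^*$ be its reflection in the real axis. By \eqref{bounded}, $\dist(\mathcal R\cup\mathcal R^*,\Xi)\to\infty$ uniformly on $\mathcal W$.

For $-3y_2\le y\le-y_1/4$, Theorem \ref{mv} gives
\[
\E|Q(z)|^2\ll\sum_n\Lambda(n)^2n^{-1-4\pi|y|/L}\ll_\epsilon(L/V)^2.
\]
The discs of radius $y_1/4$ centred in $\mathcal R^*$ lie in this range, and their union has area $O_\epsilon(V^2)$ for large $T$. The sub-mean value inequality gives $\E\sup_{\mathcal R^*}|Q|^2\ll_\epsilon(L/V)^2$. By \eqref{logder}, with high probability on $\mathcal W$ we have $(\zeta'/\zeta)(s(z))=o(L)$ uniformly on $\mathcal R^*$.

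The functional equation reads $f(z)=\chi(s(z))\overline{f(\bar z)}$. On $\mathcal R$, Stirling's formula gives
\[
\frac{\chi'}{\chi}(s(z))=-L+O(1),\qquad\log|\chi(s(z))|=2\pi y+o(1).
\]
Consequently
\begin{equation}\label{exponential}
\frac{f'}{f}(z)=-2\pi i+o(1)\qquad\text{uniformly on }\mathcal R.
\end{equation}
Applying \eqref{logmod} and \eqref{primes} at $z=-iy_1$, we also have $\log|f(-iy_1)|=VG+o(V)$ with high probability on $\mathcal W$. By the functional equation and \eqref{exponential},
\[
\log|f(iy)|=2\pi y+VG+o(V)\qquad(y_1\le y\le y_2).
\]
When $-1/\epsilon<G<-\epsilon$, this tends to $-\infty$ at $y_1$ and to $+\infty$ at $y_2$. So $|f(iy_0)|=|a|$ for some $y_0\in(y_1,y_2)$.

Choose $x_0\in[0,1)$ with $f(iy_0)e^{-2\pi ix_0}=a$. Integrating \eqref{exponential}, we get
\[
f(x_0+iy_0+w)=ae^{-2\pi iw}(1+o(1))\qquad(-1\le\Re w\le M,\ |\Im w|\le1).
\]
By Rouch\'e's theorem, $f-a$ has exactly one zero, counted with multiplicity, in each of the discs $|w-j|<\frac14$ for $j=0,\dots,M-1$.
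\end{proof}

\textbf{(Conclusion)} The two events just treated are disjoint. The second has probability at least $\Psi(\epsilon)-\Psi(1/\epsilon)-\epsilon-o(1)$. Apply Lemma \ref{average} to the set $\mathcal A$ of simple nontrivial $a$-points, and let $M\to\infty$. This gives
\[
\underline d(\mathcal A)\ge\Psi(\epsilon)-\Psi(1/\epsilon)+\Psi(\epsilon)(2-C(\eta))-3\epsilon.
\]
Letting $\epsilon\to0$, we obtain $\underline d(\mathcal A)\ge\frac32-\frac12C(\eta)$.

It remains to choose $\eta$. We let $\eta^2$ approximate in $L^2$ the Montgomery--Taylor function
\[
q(\alpha)=\frac{\cos(\sqrt2\,\alpha)}{\sqrt2\sin(1/\sqrt2)},\qquad|\alpha|\le\tfrac12,
\]
which is positive and has integral $1$. The even function $q(\alpha)+\int|\alpha-\alpha'|q(\alpha')\,d\alpha'$ has second derivative $q''+2q=0$ on this interval. It is therefore constant, equal to its value $q(\frac12)+\frac12$ at the endpoint. Integrating it against $q$ shows that $C(\eta)$ can be made arbitrarily close to $\frac12+\frac1{\sqrt2}\cot\frac1{\sqrt2}$. In view of \eqref{landau}, this proves Theorem \ref{simple}.\qed

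\section{Proof of Theorem \ref{sides}}
By Lemma \ref{gram}, it suffices to show that $\underline d(\mathcal G_a^+)\ge c$ and $\underline d(\mathcal G_a^-)\ge\frac12+c$. In the variable $z$, consecutive shifted Gram points in $I$ are at distance $1+o(1)$.

\textbf{(The right side)} We first find windows in which $\zeta$ is large and has too few zeros.

\begin{Lemma}[\textbf{Sparse windows}]\label{sparse}
There are absolute constants $M$, $H$ and $c_0>0$ such that the event
\[
\mathcal S=\mathcal W\cap\{G>1\}\cap\{|\Xi_M|\le M-5\}
\]
has probability at least $c_0$ for all large $T$.
\end{Lemma}
\begin{proof}
Fix one admissible $\eta$ supported in $(-\frac14,\frac14)$. Let $Y$ be the variable attached to $h_M$ by Lemma \ref{indep}, and put $\xi=\one_{\{G>1\}}Y/\sigma_{h_M}$. By \eqref{twisted} with $t=0$ and $t=1$, and by the fourth moment bound,
\[
\E\xi\to0,\qquad\E\xi^2\to\Psi(1),\qquad\limsup\E\xi^4\ll1.
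\]
H\"older's inequality gives $\E|\xi|\ge(\E\xi^2)^{3/2}(\E\xi^4)^{-1/2}$. So there is an absolute constant $b>0$, independent of $M$, such that $\E\max(-\xi,0)\ge2b$ for large $T$. Since $\E\xi^2\le1$, the Cauchy--Schwarz inequality gives
\[
2b\le b+\Prob(\xi<-b)^{1/2}.
\]
Thus $\Prob(\xi<-b)\ge b^2$.

Choose $H$ by Lemma \ref{tight} with $\epsilon=b^2/2$. By Lemma \ref{window} and \eqref{linear}, with high probability on $\mathcal W\cap\{\xi<-b\}$ we have $G>1$ and
\[
|\Xi_M|\le M-b\,\sigma_{h_M}+O(H).
\]
As $\sigma_{h_M}\to\infty$ with $M$, we can fix $M$ so that the right side is at most $M-5$. Then $c_0=b^2/4$ has the required property.
\end{proof}

We claim that, with high probability on $\mathcal S$, some $z\in I$ has $s(z)\in\mathcal G_a^+$.

On $\mathcal W$, the number of points of $\Xi$ with $-2\le x\le M+2$ is at most a constant $n_0$, by \eqref{bounded}. Put $\delta=1/(4n_0+4)$. Consider the union of the open discs of radius $\delta$ centred at the points of $\Xi$, and let $\Omega$ be the union of those of its components that meet $[1,M-1]$. Each of these components has diameter less than $\frac12$. Hence $\Omega\subset\{0<x<M,\ |y|<1\}$.

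With $t=\tau+2\pi z/L$, define
\[
F_0(z)=Z(t),\qquad F(z)=Z(t)-2|a|\cos(\theta(t)+\varphi).
\]
Both functions are holomorphic near $\mathcal R_M$ and real on the real axis. On $\mathcal R_M$ we have $\Im\theta(t)=O(1)$, so $|F_0|\asymp|f|$ and $F-F_0=O_a(1)$. By Lemma \ref{dichotomy}(ii), with high probability on $\mathcal S$,
\[
|F-F_0|<|F_0|\qquad\text{at every $z\in\mathcal R_M$ with }\dist(z,\Xi)\ge\delta.
\]
This has two consequences. Every zero of $F$ in $[1,M-1]$ lies in $\Omega$. Also, by Rouch\'e's theorem, $F$ and $F_0$ have the same number of zeros in $\Omega$. Therefore $F$ has at most $|\Xi_M|\le M-5$ zeros in $[1,M-1]$.

Suppose now that no $z\in I$ has $s(z)\in\mathcal G_a^+$. At a shifted Gram point in $I$ with $\theta(t)+\varphi=n\pi$, we then have
\[
(-1)^nF(z)=|a|\Big(\frac{\zeta(\frac12+it)}a-2\Big)<0.
\]
The interval $[1,M-1]$ contains at least $M-3$ consecutive shifted Gram points. So $F$ has at least $M-4$ zeros there. This contradiction proves the claim.

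Lemma \ref{average} now gives $\underline d(\mathcal G_a^+)\ge c$, where $c=c_0/(M+2)$ does not depend on $a$.

\textbf{(The left side)} The values $a$ and $-a$ have the same shifted Gram points, and $\zeta/a<-1$ on $\mathcal G_{-a}^+$. Let $\mathcal A$ be the set of points $\frac12+it$, with $t$ a shifted Gram point, at which $|\zeta|<|a|$. Then $\mathcal A$ and $\mathcal G_{-a}^+$ are disjoint subsets of $\mathcal G_a^-$. We have just shown that $\underline d(\mathcal G_{-a}^+)\ge c$.

To estimate $\mathcal A$, take any $\epsilon>0$ and any $M$, and choose $H=H(\epsilon)$ by Lemma \ref{tight}. By Lemma \ref{dichotomy}(i), with high probability on $\mathcal W\cap\{G<-\epsilon\}$ the whole of $I$ lies in the lemniscate $\{|f|<|a|\}$. The interval $I$ contains at least $M-1$ shifted Gram points. Lemma \ref{average} gives
\[
\underline d(\mathcal A)\ge(\Psi(\epsilon)-\epsilon)\frac{M-1}{M+2}.
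\]
Letting $M\to\infty$ and then $\epsilon\to0$, we get $\underline d(\mathcal A)\ge\frac12$. Hence $\underline d(\mathcal G_a^-)\ge\frac12+c$, which completes the proof.\qed

\end{document}
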